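\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Strings of wall divisors]{Strings of wall divisors and numerical criteria on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wall divisors on a hyperk\"ahler manifold are known to be preserved by deformations. We prove that they also propagate between classes of different squares, along root strings. For $b_2\geq7$ they are determined by their square and an explicit congruence. If the Fujiki constant is one and the lattice contains two hyperbolic planes, they are characterized by one inequality for each element of the discriminant group.
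\end{abstract}

\maketitle

\section*{Introduction}

The K\"ahler cone of a hyperk\"ahler manifold is a chamber of the positive cone, bounded by hyperplanes orthogonal to wall divisors. Mongardi introduced these divisors and proved that they remain wall divisors on every deformation where they have type $(1,1)$ \cite[Theorem 1.3]{mo}. Related results were obtained by Bayer, Hassett and Tschinkel \cite{bht} and by Amerik and Verbitsky \cite{av1}, whose MBM classes are the same objects \cite{klm}. Amerik and Verbitsky later showed that, if $b_2\geq5$, primitive wall divisors form finitely many monodromy orbits \cite{av2}. A singular version of the theory is in \cite{lmp}.

Deformation invariance moves a wall divisor inside its monodromy orbit. It neither describes that orbit nor relates it to any other. For the four known deformation types the orbits have been listed one type at a time, using moduli spaces of sheaves \cite{bm,bht,mo,yo,mr,mon}. Hassett and Tschinkel \cite{ht} had expected a single lower bound on the square of a curve class to be the only condition. This is false, but it becomes true in all four lists if the bound may depend on the image of the class in the discriminant group. Our aim is to obtain statements of this kind without knowing the deformation type.

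Our first result relates distinct orbits, on any hyperk\"ahler manifold with $b_2\geq5$. Let $R$ be a curve class dual to a wall divisor and let $F$ be the class ruling a prime exceptional divisor on some deformation. Suppose that $R$ and $F$ span a primitive sublattice. Then
\[
\text{every } R'\in R+\Z F \text{ with } R^2\leq R'^2<0 \text{ is dual to a wall divisor}
\]
(Theorem \ref{thm:string} and Corollary \ref{cor:string}). Deformation invariance accounts for the two ends of this string, which are exchanged by a reflection. The classes in between have different squares, so no deformation reaches them.

The second result replaces parallel transport by a congruence. For a primitive curve class, being dual to a wall divisor depends only on the square and on the residue modulo $N\cdot H^2(X,\Z)$, with $N$ explicit (Theorem \ref{thm:congr}). This holds whenever $b_2\geq7$. If the lattice is even and contains $U^2$, then $N$ is the Fujiki constant $c$.

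Together they prove the corrected prediction of Hassett and Tschinkel for all manifolds with $c=1$ whose lattice contains $U^2$. There is a function $m$ on the discriminant group such that a primitive curve class $R$ is dual to a wall divisor if and only if
\[
-m([R])\leq R^2<0
\]
(Theorem \ref{thm:main}). Each value of $m$ can be read from the Mori cone of one manifold of Picard rank two (Corollary \ref{cor:ranktwo}). One would like this for every $c$. For $c>1$ we obtain it only under the assumptions of Proposition \ref{prop:threshold}, which hold in the known examples.

Section \ref{sec:strings} uses only published results. Theorems \ref{thm:congr} and \ref{thm:main} also depend on the 2026 preprints on Lagrangian fibrations quoted in Theorem \ref{thm:syz}.

Several ideas are borrowed. Rational curves are obtained by deforming reducible ones, a method which goes back to Bogomolov and Mumford; see \cite{ran,cmp} for higher dimensions. The usual dimension count is not available for the reducible curves which occur here, so we first enlarge the deformation problem, as one does for Kuranishi models in Gromov--Witten theory. The action of translations on cohomology is familiar from elliptic surfaces; see \cite{og} for hyperk\"ahler manifolds. The computation in Lemma \ref{lem:theta} follows \cite{ro,dhmv}.

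\subsection*{Notations}
Throughout, $X$ is a hyperk\"ahler manifold of dimension $2n$ with $b_2\geq5$, and $\Lambda=H^2(X,\Z)$ carries the primitive integral Beauville--Bogomolov form. Outside integrals, $x^2$ means $(x,x)$. The Fujiki constant $c$ is defined by
\[
\int_X x^{2n}=c\,\frac{(2n)!}{2^n n!}\,(x,x)^n .
\]
Classes of curves are taken in $H_2(X,\Z)/\text{torsion}=\Lambda^\vee\subset\Lambda_\Q$. The image of $R\in\Lambda^\vee$ in $A_X=\Lambda^\vee/\Lambda$ is $[R]$. For $x\in\Lambda$ we write $(x,\Lambda)=\dv(x)\Z$, and $U$ is the hyperbolic plane.

A \emph{deformation} of $X$ is a marked manifold $Y$ in the same component of the moduli space as $X$. We identify $H^2(Y,\Z)$ with $\Lambda$. The monodromy group is $\Mon^2\subset O(\Lambda)$. If $R$ has type $(1,1)$ on $Y$, then $\Def(Y,R)$ is the smooth hypersurface of the Kuranishi space where it keeps this type. All stable maps have genus zero.

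\section{Strings of wall divisors}\label{sec:strings}

\begin{defn}
A class $R\in\Lambda_\Q$ with $R^2<0$ is a \emph{wall class} if it is proportional to a wall divisor on some deformation of $X$. A class $F$ is a \emph{root} if $F=-2D/D^2$, where $D$ is the class of a prime divisor of negative square on some projective deformation of $X$.
\end{defn}

By \cite[Theorem 1.3]{mo}, a wall class is proportional to a wall divisor on every deformation where it has type $(1,1)$. In particular the set of wall classes is preserved by $\Mon^2$. We use the following facts.

\begin{enumerate}
\item[(W1)] Suppose that $\Pic(Y)_\Q=\Q R$ with $R^2<0$. Then $R$ is a wall class if and only if $Y$ contains a curve \cite{av1}, and in this case $Y$ contains a rational curve \cite{hu2}. By specialization, on any deformation where a wall class has type $(1,1)$, a nonzero multiple of it is a sum of rational curves.
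\item[(W2)] Primitive wall classes have bounded square \cite{av2}. So the wall classes of type $(1,1)$ on $Y$ define a locally finite arrangement of hyperplanes in the positive cone. Its chambers are the K\"ahler cones of the deformations having the same period as $Y$ \cite[Section 6]{av1}, \cite[Section 5]{ma2}.
\item[(W3)] A root $F=-2D/D^2$ is a wall class in $\Lambda^\vee$, and the reflection $s_F$ lies in $\Mon^2$. If $F$ is primitive, a prime divisor of class $D$ on a projective deformation is covered by rational curves of class $F$. If $D$ has type $(1,1)$ on $Y$ and is positive on the K\"ahler cone, then it is the class of a prime divisor at all points of $\Def(Y,F)$ outside a proper analytic subset. See \cite{ma1} and \cite[Section 6]{ma2}.
\end{enumerate}

We also recall two facts on rational curves in a hyperk\"ahler manifold $(Y,\sigma)$. First, every component of the space of nonconstant maps $\PP^1\to Y$ has dimension at least $2n+1$ \cite{ran,av1}. Second, let $\Gamma\subset Y\times Y$ be swept out by pairs of points lying on connected curves with rational components. Then the symplectic form $p_1^*\sigma-p_2^*\sigma$ vanishes on $\Gamma$, so
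\begin{equation}\label{eq:isotropic}
\dim\Gamma\leq 2n .
\end{equation}
The next lemma is a form of bend and break which does not need projectivity.

\begin{lem}\label{lem:rigid}
Let $\beta\in\Lambda^\vee$ and let $x\neq y$ be points of $Y$. Suppose that in every stable map of class $\beta$ with two marked points, sent to $x$ and $y$, the marked points lie on the same component. Then, up to the action of $\C^*$, there are finitely many maps $g\colon\PP^1\to Y$ of class $\beta$ with $g(0)=x$ and $g(\infty)=y$.

Hence an irreducible family of maps of class $\beta$ has dimension at most $2n+1$ if this hypothesis holds for $(g(0),g(\infty))$ with $g$ general.
\begin{proof}
These stable maps form a compact analytic space. Parametrize the component carrying the marked points so that they become $0$ and $\infty$. Fix charts centred at $x$ and $y$. Let $a_k$ be any coordinate of the Taylor coefficient of order $k$ at $0$, and $b_l$ any coordinate of the one of order $l$ at $\infty$. The products $a_k^lb_l^k$ do not depend on the parametrization. They are holomorphic functions on a compact space, so they are locally constant.

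Near a given $g$, rescale so that some $a_{k_0}$ equals $1$. Then all the $b_l$ are locally constant. One of them is nonzero, so all the $a_k$ are locally constant too. Thus the maps with irreducible domain are isolated points of this compact space, which proves the first claim. The second follows from \eqref{eq:isotropic}.
\end{proof}
\end{lem}

The hypothesis of the lemma holds for all $x\neq y$ if stable maps of class $\beta$ have only one nonconstant component.

\begin{thm}\label{thm:string}
Let $F$ be a root and let $R\in\Lambda^\vee$ satisfy $R^2<0$ and $(R,F)\geq0$. Suppose that $R,F$ is a basis of a primitive sublattice of $\Lambda^\vee$. If $R-tF$ is a wall class for some rational number $t\geq0$, then $R$ is a wall class.
\begin{proof}
We find a rational curve of class $jR-sF$, attach to it $s$ curves of class $F$, and show that curves of class $jR$ survive along the Hodge locus of $R$.

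\smallskip
\emph{Step 1: the manifold.} Put $T=\Z R\oplus\Z F$. As $T$ contains a negative vector, $T^\perp$ contains positive planes. By surjectivity of the period map \cite{hu1} there is a deformation $Y$ with $\Pic(Y)_\Q=T_\Q$. By (W2) we can choose it so that $F$ is positive on the K\"ahler cone and $F^\perp$ supports a facet of this cone. Let $H$ be a general point of the facet, so that $(H,R)\neq0$. The isometry $-s_F$ fixes $F$ and preserves both $T$ and the set of wall classes. Replacing $R$ by $-s_F(R)$ if necessary, we may assume $(H,R)>0$.

Every curve on $Y$ has class $aR+bF$ with $a,b\in\Z$, and $a\geq0$ because $H$ is nef. We call $a$ the \emph{degree} of the curve. If $a=0$ then $b>0$. In particular every effective cycle of class $F$ is irreducible and reduced.

Projective manifolds are dense in $\Def(Y,F)$. By (W3) and specialization, $Y$ has an effective divisor whose class is a positive multiple of $F$ and which is covered by rational curves of class $F$. Some component $E$ of it has $(E,F)<0$, so $E$ contains every curve of degree zero. Therefore $E$ is the only component, and
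\begin{equation}\label{eq:E}
(E,F)\leq-1,\qquad (E,R)\geq0 .
\end{equation}
By Lemma \ref{lem:rigid}, rational curves of class $F$ depend on at most $2n-2$ parameters. So there is a smooth dense Zariski open subset $E^\circ\subset E$ such that only finitely many of them pass through each point of $E^\circ$.

\smallskip
\emph{Step 2: the curve.} By (W1), a positive multiple of $R-tF$ is a sum of rational curves. One of them has class $aR-kF$ with $a>0$ and $k\geq0$. Among all maps $\PP^1\to Y$ with a class of this form, let $j$ be the least value of $a$. Let $s$ be the largest value of $k$ occurring with $a=j$; it exists because a K\"ahler class is positive on $F$ and on these curves. Put $\beta=jR-sF$. By \eqref{eq:E},
\begin{equation}\label{eq:points}
(E,\beta)\geq s .
\end{equation}
A stable map of class $jR-kF$ with $k\geq0$ has a component of positive degree whose coefficient of $F$ is nonpositive. That component has degree at least $j$. Hence:
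\begin{enumerate}
\item[($*$)] a stable map of class $jR-kF$ with $k\geq0$ has exactly one component of positive degree. For $k=s$ it has no other nonconstant component.
\end{enumerate}

Consider such a stable map with two marked points, sent to distinct points outside $E$. A tree attached to the component of positive degree is mapped into $E$ unless it is contracted. By stability a contracted tree would carry both marked points, which is impossible. So both marked points lie on the component of positive degree, and Lemma \ref{lem:rigid} gives
\begin{equation}\label{eq:upper}
\dim\{g\colon\PP^1\to Y \mid g_*[\PP^1]=jR-kF,\ k\geq0,\ g(0)\notin E\}\leq 2n+1 .
\end{equation}

We claim that some map $\varphi\colon\PP^1\to Y$ of class $\beta$ has image not contained in $E$. Take a component of the compact space of rational curves of class $\beta$. By Ran's bound and Lemma \ref{lem:rigid}, the pairs of points on its members fill an irreducible subvariety $\Gamma\subset Y\times Y$ of dimension $2n$. Suppose that all these curves lie in $E$. Choose a compact irreducible family of triples $(x,y,C)$ dominating $\Gamma$, where $(x,y)\in\Gamma$ and $C$ is a rational curve of class $F$ through $y$. The pairs $(x,z)$ with $z\in C$ fill an irreducible variety containing $\Gamma$. By \eqref{eq:isotropic} it equals $\Gamma$.

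So, for a fixed triple, every point of $C$ is joined to $x$ by a rational curve of class $\beta$. For points other than $x$ there are finitely many such curves, by Lemma \ref{lem:rigid}. We obtain a $\PP^1$-bundle over a compact curve, with a map to $Y$ under which the fibres have class $\beta$, one section is contracted to $x$, and another section maps onto $C$. The second homology of this surface is spanned by a fibre and the first section. Thus $F$ is proportional to $\beta$, a contradiction. This proves the claim.

\smallskip
\emph{Step 3: enlarging the deformation problem.} The curve $\varphi$ may meet $E$ only at special points. We add parameters which allow it to move. Let $\mathcal Y\to S$ be the Kuranishi family of $Y=Y_0$. Choose a chart $B\times S$ of $\mathcal Y$ around a general point of the image of $\varphi$, where $B\subset\C^{2n}$ is a ball and $B\times\{0\}$ misses $E$. Choose a smaller ball $B'\Subset B$ and a coordinate $z$ on $\PP^1$ with $\varphi(\{|z|\leq2\})\subset B'$.

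Let $Z=\varphi^{-1}(E)$, a finite subset of $\{|z|>2\}$. For $d$ large, the polar parts
\[
\tau(z)=\tau_1z^{-1}+\dots+\tau_dz^{-d},\qquad \tau_i\in\C^{2n},
\]
seen as \v Cech cocycles on the annulus $1<|z|<2$, span $H^1(\PP^1,\varphi^*T_Y(-Z))$. Let $P$ be a small ball around $0$ in the space of these $\tau$. Glue
\[
\{|z|<2\}\times B'\times S\times P\qquad\text{to}\qquad \{1<|z|\leq\infty\}\times\mathcal Y\times P
\]
over the annulus, by $(z,u,v,\tau)\mapsto(z,u+\tau(z),v,\tau)$. The graph of the gluing map is closed, so the result is a Hausdorff complex manifold. It is a smooth family over $S\times P$, whose fibres $W_{v,\tau}$ have dimension $2n+1$ and map to $\PP^1$. The fibre $W_{v,0}$ is an open subset of $\PP^1\times Y_v$, and $\varphi$ is a section of $W_{0,0}\to\PP^1$.

Let $\mathcal M$ be the analytic space of stable maps to the $W_{v,\tau}$ which have degree one over $\PP^1$. Each consists of a section, together with trees lying in fibres over points with $|z|>1$. Let $K\subset\mathcal M$ consist of the stable maps to $W_{0,0}$ whose section is $\varphi$ and whose trees have total class $sF$. Such trees can only lie over $Z$. So $K$ is the same as the corresponding set of stable maps to $\PP^1\times Y$, and it is compact.

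From now on we work in a neighbourhood of $K$. There the anticanonical degree of our stable maps is $2$. The usual lower bound, given by the expected dimension, shows that at every point
\begin{equation}\label{eq:lower}
\dim\mathcal M\geq 2+(2n+1-3)+\dim S+\dim P=2n+\dim S+\dim P .
\end{equation}

We now forget the trees. Let $\rho\colon\mathcal M\to S\times P\times J$ record $(v,\tau)$ and the $r$-jet of the section at $z=0$, where $J$ is the space of such jets. A decreasing chain of analytic subsets of $\mathcal M\times\mathcal M$ is stationary near the compact set $K\times K$. So we can fix $r$ such that, near $K$, two stable maps with the same image under $\rho$ have the same section. Then, near $K$, the fibre of $\rho$ over the point $o=\rho(K)$ is $K$ itself. Hence $\rho$ restricts to a proper map from a neighbourhood $\mathcal M'$ of $K$ to a neighbourhood of $o$. By Remmert's theorem, $\mathcal I=\rho(\mathcal M')$ is analytic.

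\smallskip
\emph{Step 4: the dimension of $\mathcal I$.} Consider the space of pairs $(\tau,g)$, where $g$ is a section of $W_{0,\tau}$. By the choice of $P$, this space is smooth at $(0,\varphi)$, and evaluation at each point of $Z$ is a submersion to $Y$. By Sard's theorem a general $g$ close to $\varphi$ meets $E$ transversally, in $(E,\beta)$ points, all of which map to $E^\circ$. By \eqref{eq:points} we can choose $s$ of these points and attach at each of them a rational curve of class $F$. Call the resulting stable map $w$.

Rational curves of class $F$ form a compact family. So, as $(\tau,g)$ tends to $(0,\varphi)$, a subsequence of the $w$ converges to a point of $K$. These $w$ eventually lie in $\mathcal M'$, and $\rho(w)\to o$. Each $w$ is isolated in its fibre of $\rho$. Indeed a nearby point of the fibre consists of the same section $g$ and of $s$ curves of class $F$ meeting it, and there are finitely many such curves. By \eqref{eq:lower}, $\mathcal I$ has dimension at least $2n+\dim S+\dim P$ at $\rho(w)$. By semicontinuity the same holds at $o$.

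\smallskip
\emph{Step 5: conclusion.} The set $\mathcal I_0=\mathcal I\cap\{\tau=0\}$ has dimension at least $2n+\dim S$ at $o$. Its points come from stable maps of class $jR$ to the manifolds $Y_v$, so $\mathcal I_0$ maps into $\Def(Y,R)$. A point of $\mathcal I_0$ over $v=0$ is the jet of a map $g\colon\PP^1\to Y$ with $g(0)\notin E$. Near $o$ this map is nonconstant, so it is the component of positive degree in ($*$). Its class is therefore $jR-kF$ with $k\geq0$. By \eqref{eq:upper}, the fibre of $\mathcal I_0\to S$ has dimension at most $2n+1$ at $o$.

Thus $\mathcal I_0\to S$ has generic rank at least $\dim S-1$ on some component, and its image contains an open subset of $\Def(Y,R)$. A very general point of this subset is a manifold with $\Pic_\Q=\Q R$ which contains a curve. By (W1), $R$ is a wall class.
\end{proof}
\end{thm}

\begin{cor}\label{cor:string}
Let $R$ be a wall class and $F$ a root, forming a basis of a primitive sublattice of $\Lambda^\vee$. Then every $R'\in R+\Z F$ with $R^2\leq R'^2<0$ is a wall class.
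\begin{proof}
The class $-F=s_F(F)$ is a root, and $s_F(R)\in R+\Z F$ is a wall class. So we may assume that $(R',F)$ and $(R,F)$ are nonnegative. The quantity $x^2+(x,F)^2/|F^2|$ is constant on $R+\Z F$, hence $(R,F)\geq(R',F)$. This means that $R=R'-tF$ with $t\geq0$, and Theorem \ref{thm:string} applies to $R'$.
\end{proof}
\end{cor}

\section{Numerical invariance}

For $\ell$ isotropic and $a\in\ell^\perp$, the Eichler transvection is the isometry
\[
t(\ell,a)\colon x\mapsto x+(x,\ell)a-(x,a)\ell-\tfrac12a^2(x,\ell)\ell .
\]
It is additive in $a$, depends only on $a$ modulo $\ell$, and satisfies $t(k\ell,a)=t(\ell,ka)$. We realize such isometries by translations in Lagrangian fibrations, using the following results.

\begin{thm}\label{thm:syz}
Let $\ell$ be a nonzero nef isotropic line bundle on a projective hyperk\"ahler manifold $Y$. Then $\ell$ is semiample \cite{em,oa1}, so it defines an equidimensional Lagrangian fibration $\pi$ \cite{mat}. The base of $\pi$ is $\PP^n$ \cite{oa2}, and $\pi$ has no multiple fibres in codimension one \cite{kv}.
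\end{thm}

\begin{lem}\label{lem:fibration}
Let $T\subset\Lambda$ be a primitive sublattice of signature $(1,r)$ and let $\ell\in T$ be primitive and isotropic. There is a projective deformation $Y$ with $\Pic(Y)=T$, and a Lagrangian fibration $\pi\colon Y\to\PP^n$ with $\pi^*\mathcal O(1)=\ell$. If $\omega\in T$ and $d=(\omega,\ell)>0$, then $\omega$ restricts on a smooth fibre to a polarization of Euler characteristic $cd^n$.
\begin{proof}
Choose a period with Picard lattice $T$. After conjugating it if necessary, $\ell$ lies in the closure of the positive cone. Let $\alpha$ be a general point of this cone and $\alpha_k=\alpha+k\ell$. If $R$ is a primitive wall class of type $(1,1)$ orthogonal to $\alpha_k$, the Cauchy--Schwarz inequality in $\alpha_k^\perp$ gives
\[
(R,\ell)^2\leq|R^2|\,(\alpha,\ell)^2/\alpha_k^2 .
\]
For $k\gg0$ this forces $(R,\ell)=0$ by (W2). Then $(R,\alpha)=0$, which is impossible. So the $\alpha_k$ eventually stay in one chamber, and we take the corresponding $Y$. On it $\ell$ is nef, and Theorem \ref{thm:syz} gives $\pi$ with $\pi^*\mathcal O(1)=\mu\ell$ for some $\mu\geq1$.

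The sheaves $R^i\pi_*\ell$ are torsion free \cite{ko}, and $\chi(\ell)=\chi(\mathcal O_Y)\neq0$. So $\ell$ has nonzero cohomology on the general fibre. Being numerically trivial there, it is trivial there. Hence $\ell$ is the class of a vertical divisor $G$, and $\mu G$ is the pullback of a divisor of degree one. As there are no multiple fibres in codimension one, $\mu=1$.

A fibre therefore has class $\ell^n$. The Fujiki relation gives $\int\ell^nx^n=n!\,c\,(x,\ell)^n$ for all $x$. By the Hodge index theorem, classes in $T\cap\ell^\perp$ are numerically trivial on smooth fibres. The last claim follows.
\end{proof}
\end{lem}

\begin{prop}\label{prop:transv}
Let $\ell\in\Lambda$ be primitive and isotropic, with $\dv(\ell)=d$. Then $cd^n\in\Z$, and $t(\ell,cd^{n-1}a)\in\Mon^2$ for every $a\in\Lambda\cap\ell^\perp$.
\begin{proof}
The lattice $\ell^\perp/\Z\ell$ has a basis $v_1,\dots,v_r$ with $r\geq3$ and $v_1^2<0$. It is generated by the primitive vectors $v_i+kv_1$ with $i\geq2$ and $k\gg0$. So we may assume that $a$ is primitive modulo $\ell$ and that $a^2\ll0$. Then $\Q a+\Q\ell$ contains no wall class, by (W2).

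Choose $\omega\in\Lambda$ with $(\omega,\ell)=d$. Apply Lemma \ref{lem:fibration} to the saturation of $\langle\ell,\omega,a\rangle$, and put $\chi=cd^n\in\Z$. A vertical prime divisor has class in $\Q a+\Q\ell$. By (W3) it cannot have negative square, so it is proportional to $\ell$.

The generic fibre of $\pi$ is a torsor under an abelian variety $A$, and $\omega$ defines an isogeny $\phi\colon A\to A^\vee$ whose kernel is killed by $\chi$. Hence there is $\psi\colon A^\vee\to A$ with $\phi\psi=\chi$. The line bundle $a$ is a rational point of $A^\vee$. Translation by $\psi(a)$ is a birational automorphism $g$ of $Y$, and $g^*\in\Mon^2$ by \cite{hu2}. By construction $g^*\ell=\ell$, and
\[
g^*\omega\equiv\omega+\chi a,\qquad g^*a\equiv a \pmod{\Q\ell}.
\]
The symplectic form pairs the invariant vector fields on a smooth fibre perfectly with the tangent space of the base. Since $g$ acts trivially on both, it preserves the symplectic form. So $g^*$ is the identity on the transcendental lattice.

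Thus $g^*$ and $t(\ell,\chi a/d)$ differ by an isometry of the form $x\mapsto x+\lambda(x)\ell$. Such an isometry satisfies $\lambda(x)(x,\ell)=0$ for all $x$, so it is the identity.
\end{proof}
\end{prop}

Let $L$ be an even lattice containing $U^2$. Let $G_N(L)$ be the group generated by the $t(\ell,Na)$, where $\ell\in L$ is isotropic with $\dv(\ell)=1$ and $a\in L\cap\ell^\perp$. It acts trivially on $L^\vee/NL$. Eichler's criterion \cite[Proposition 3.3]{ghs} says that primitive vectors of $L^\vee$ with the same square and the same image in $L^\vee/L$ lie in one orbit of $G_1(L)$. In particular, given a primitive $R\in L^\vee$, we can write
\begin{equation}\label{eq:normal}
L=\langle e,f\rangle\oplus\langle e_1,f_1\rangle\oplus L_0,\qquad R=f+\alpha e+\lambda,
\end{equation}
where $e,f$ and $e_1,f_1$ are hyperbolic pairs, $\alpha\in\Z$ and $\lambda\in L_0^\vee$. We need the criterion at level $N$.

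\begin{lem}\label{lem:eichler}
Suppose that $L$ has rank at least $5$. Let $R,R'\in L^\vee$ be primitive, with $R^2=R'^2\neq0$ and $R'-R\in NL$. Then $R$ and $R'$ lie in one orbit of $G_N(L)$.
\begin{proof}
Write $R$ as in \eqref{eq:normal} and put $L_1=\langle e,f\rangle^\perp$. Let $M$ be the product of the primes which divide the integer $k=2\det(L)^2R^2$ and do not divide $N$. The groups $G_N(L)$ and $G_1(L)$ induce the same automorphisms of $L^\vee/ML^\vee$. By Eichler's criterion we may therefore assume $R'\equiv R$ modulo $ML^\vee$. Then $u=(R',e)$ is congruent to $1$ modulo $NM$, so it is prime to $k$.

Let $R_1$ be the projection of $R'$ to $L_1^\vee$, and let $p$ be a prime dividing $u$. Then $p$ is odd, $L_1\otimes\Z_p$ is unimodular, and $R_1^2\equiv R^2$ is a unit modulo $p$. By Witt's theorem, an isometry of $L_1\otimes\Z_p$ takes $R_1$ to $f_1+\frac12R_1^2e_1$. We can give it trivial determinant and spinor norm, because $R_1^\perp$ is unimodular of rank at least $2$. By strong approximation \cite[104:4]{om}, one isometry of $L_1$ agrees with these modulo $u$. So, after changing the hyperbolic pair $e_1,f_1$ in $L_1$, we have $(R',e_1)=1-yu$ with $y\in\Z$.

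Put $\ell=e_1+ye$ and $a=f-yf_1$. Then $\ell^2=(\ell,a)=(\ell,e)=0$ and $(R',\ell)=(a,e)=1$. Applying $t(\ell,(1-u)a)\in G_N(L)$ to $R'$, we get $(R',e)=1$. Now $R-R'\in NL\cap e^\perp$, and $t(e,R-R')$ takes $R'$ to $R+ze$ for some $z$. Comparing squares gives $z=0$.
\end{proof}
\end{lem}

\begin{thm}\label{thm:congr}
Let $\delta$ be the exponent of $A_X$. Suppose that one of the following holds:
\begin{itemize}
\item $\Lambda$ is even and contains $U^2$, and $N=c$;
\item $b_2\geq7$ and $N=4c\,\delta^{n+1}$.
\end{itemize}
Then $N$ is an integer. Two primitive classes $R,R'\in\Lambda^\vee$ with $R^2=R'^2<0$ and $R'-R\in N\Lambda$ lie in the same monodromy orbit. In particular, one is a wall class if and only if the other is.
\begin{proof}
In the first case Proposition \ref{prop:transv} gives $c\in\Z$ and $G_c(\Lambda)\subset\Mon^2$, and we apply Lemma \ref{lem:eichler}.

In the second case, $\Lambda_\Q$ has Witt index at least two by Meyer's theorem. Let $L$ be a maximal even overlattice of $\Lambda(2)$. In a maximal lattice every primitive isotropic vector splits off a hyperbolic plane, so $L$ contains $U^2$. We have
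\[
\Lambda\subset L\subset L^\vee\subset\tfrac12\Lambda^\vee\subset\tfrac1{2\delta}\Lambda .
\]
The divisibility of a primitive vector of $\Lambda$ divides $\delta$, so $c\delta^n\in\Z$. A generator of $G_{N/2}(L)$, written for the form of $\Lambda$, is $t(\ell,Na)$ with $\ell,a\in L$. This equals $t(2\delta\ell,c\delta^{n-1}\cdot2\delta a)$, which lies in $\Mon^2$ by Proposition \ref{prop:transv}.

Let $r>0$ be such that $rR$ is primitive in $L^\vee$. Then $2r\in\Z$, because $R$ is primitive in $\Lambda^\vee$. So $rR'-rR\in\frac N2L$. In particular $rR'\in L^\vee$, and by symmetry between $R$ and $R'$ it is primitive there. Lemma \ref{lem:eichler} applies to $rR$ and $rR'$.
\end{proof}
\end{thm}

\section{On manifolds with Fujiki constant one}

In this section $\Lambda$ contains $U^2$. We first check that a root can be placed in any numerically possible position with respect to a given class.

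\begin{lem}\label{lem:position}
Suppose that $\Lambda$ is even. Let $R,F\in\Lambda^\vee$ be primitive and let $x\in(R,F)+\Z$. Then the orbit of $F$ under $G_1(\Lambda)$ contains a class $F'$ such that $(R,F')=x$ and $R,F'$ is a basis of a primitive sublattice.
\begin{proof}
Write $R$ as in \eqref{eq:normal}, with $L=\Lambda$, and let $\nu\in L_0^\vee$ represent $[F]$. Put
\[
F'=f_1+\tfrac12(F^2-\nu^2)e_1+\nu+\bigl(x-(\lambda,\nu)\bigr)e .
\]
The coefficients are integers, and $F'^2=F^2$, $[F']=[F]$, $(R,F')=x$. Pairing $R,F'$ with $e,e_1$ gives the identity matrix, so they span a primitive sublattice. We conclude by Eichler's criterion.
\end{proof}
\end{lem}

For $\gamma\in A_X$, let $m(\gamma)$ be the largest value of $-R^2$ among the primitive wall classes $R$ with $[R]=\gamma$. It is finite by (W2). If there are no such classes, put $m(\gamma)=0$.

\begin{prop}\label{prop:threshold}
Suppose that $\Lambda$ is even, that $G_1(\Lambda)\subset\Mon^2$, and that there is a primitive root $F$. Then a primitive class $R\in\Lambda^\vee$ is a wall class if and only if $-m([R])\leq R^2<0$.
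\begin{proof}
By Eichler's criterion, whether $R$ is a wall class depends only on $R^2$ and $[R]$. Moreover $[R]$ determines $R^2$ modulo $2$. So it suffices to start from a primitive wall class $R$ with $R^2<-2$, and to find a primitive wall class $R_2$ with $[R_2]=[R]$ and $R_2^2=R^2+2$.

Put $\kappa=-F^2$. By Lemma \ref{lem:position} there is a root $F_1$ in the orbit of $F$, spanning a primitive sublattice with $R$, such that $x=(R,F_1)$ satisfies $\kappa/2\leq x<1+\kappa/2$. The class $R_1=R+F_1$ is primitive and
\[
R^2\leq R_1^2=R^2+2x-\kappa<R^2+2<0 .
\]
By Corollary \ref{cor:string}, $R_1$ is a wall class. Next, $(R_1,-F_1)=\kappa-x$. So there is a root $F_2$ in the orbit of $-F_1$, spanning a primitive sublattice with $R_1$, such that $(R_1,F_2)=1+\kappa-x$. The class $R_2=R_1+F_2$ is primitive, $[R_2]=[R]$, and
\[
R_2^2=R_1^2+2(1+\kappa-x)-\kappa=R^2+2 .
\]
By Corollary \ref{cor:string} again, $R_2$ is a wall class.
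\end{proof}
\end{prop}

\begin{lem}\label{lem:theta}
If $c=1$, then $\Lambda$ is even, $G_1(\Lambda)\subset\Mon^2$, and there is a root $F\in\Lambda$ with $F^2=-2$ and $\dv(F)=1$.
\begin{proof}
Let $\ell,\omega$ be a hyperbolic pair in $\Lambda$. By Proposition \ref{prop:transv}, the class $t(\ell,a)\omega=\omega+a-\frac12a^2\ell$ is integral for all $a\in\langle\ell,\omega\rangle^\perp$. So $\Lambda$ is even. The same proposition gives $G_1(\Lambda)\subset\Mon^2$.

Apply Lemma \ref{lem:fibration} to $T=\langle\ell,\omega\rangle$. The map $\pi$ is flat and $\omega+t\ell$ is ample for $t\gg0$. By Kodaira vanishing $R^i\pi_*\omega=0$ for $i>0$. So $\pi_*\omega$ is locally free of rank $c=1$, say $\pi_*\omega=\mathcal O(k)$, and
\[
\chi(\omega+t\ell)=\binom{t+k+n}{n}.
\]
The Euler characteristic of a line bundle is a polynomial in its square \cite{hu1}, which here is $2t$. The constant term is $n+1$. The coefficient of $t^{n-1}$ is positive, because $\int c_2\,\alpha^{2n-2}>0$ for a K\"ahler class $\alpha$. Hence $\binom{k+n}{n}=n+1$ and $k>-(n+1)/2$, so $k=1$.

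Therefore $F=\omega-\ell$ is effective and $F-\ell$ is not. As $(F,\ell)=1$, a divisor of class $F$ has exactly one component not orthogonal to $\ell$, with multiplicity one. Any other component would be a positive multiple of $\ell$, so there is none. Thus $F$ is the class of a prime divisor of square $-2$, and it is a root.
\end{proof}
\end{lem}

\begin{thm}\label{thm:main}
Let $X$ be a hyperk\"ahler manifold with $c=1$ whose lattice contains $U^2$, and let $Y$ be any deformation of $X$. A divisor $D\neq0$ on $Y$ is a wall divisor if and only if $R=D/\dv(D)$ satisfies
\begin{equation}\label{eq:threshold}
-m([R])\leq R^2<0 .
\end{equation}
Let $\omega$ be a K\"ahler class on $Y$, and let $\mathcal R$ be the set of primitive classes $R\in\Lambda^\vee$ of type $(1,1)$ which satisfy \eqref{eq:threshold} and $(R,\omega)>0$. The K\"ahler cone of $Y$ consists of the classes in the positive cone which are positive on $\mathcal R$. If $Y$ is projective, its Mori cone is the closed cone generated by $\mathcal R$ and the positive cone of $\Pic(Y)_{\mathbb R}$.
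\begin{proof}
The first claim follows from Lemma \ref{lem:theta} and Proposition \ref{prop:threshold}. The second follows from (W2), and the third by duality.
\end{proof}
\end{thm}

The function $m$ can be computed from finitely many Lagrangian fibrations.

\begin{cor}\label{cor:ranktwo}
Let $X$ be as in Theorem \ref{thm:main}. Let $\ell\in\Lambda$ be isotropic with $\dv(\ell)=1$, and let $R\in\Lambda^\vee$ satisfy $(R,\ell)=1$ and $R^2<0$. Let $Y$ be a deformation with $\Pic(Y)_\Q=\Q R+\Q\ell$ on which $\ell$ is nef. Then $R$ is a wall class if and only if it lies in the Mori cone of $Y$.
\begin{proof}
A wall class with $(R,\ell)>0$ lies in the Mori cone by (W1). Conversely, suppose that $R$ lies in it. The cone is then spanned by $\ell$ and by a primitive wall class $R_0=jR-i\ell$, with integers $j\geq1$ and $i\geq0$. We may assume $i\geq1$. By Lemmas \ref{lem:position} and \ref{lem:theta} there is a root $F\in\Lambda$ of square $-2$, orthogonal to $R$ and spanning a primitive sublattice with it. The class $jR-F$ is primitive, has the same image in $A_X$ as $R_0$, and
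\[
R_0^2=j^2R^2-2ij\leq j^2R^2-2=(jR-F)^2<0 .
\]
So it is a wall class by Theorem \ref{thm:main}. Now apply Theorem \ref{thm:string} with $t=1/j$.
\end{proof}
\end{cor}

Every $\gamma\in A_X$ is represented by such a class $R$, and the classes $R+k\ell$ with $k\in\Z$ take all the squares allowed by $\gamma$. So the Mori cone of this single manifold $Y$ determines $m(\gamma)$.

\subsection{The known deformation types}
Theorem \ref{thm:main} applies to manifolds of $K3^{[n]}$ and $OG10$ type. Generalized Kummer manifolds and manifolds of $OG6$ type have $c>1$, but they satisfy the assumptions of Proposition \ref{prop:threshold}; see \cite{ma3,yo,mr}. The proposition thus gives a common reason for the shape of the four known lists. By \cite{bm,bht,mo,yo,mr,mon}, the functions $m$ are the following, for $n\geq2$.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|}
\hline
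type & $A_X$ & $m$\\
\hline
$K3^{[n]}$ & $\Z/(2n-2)$ & $m(\pm r)=2+r^2/(2n-2)$ for $0\leq r\leq n-1$\\
\hline
Kummer & $\Z/(2n+2)$ & $m(\pm r)=r^2/(2n+2)$ for $0\leq r\leq n+1$\\
\hline
$OG6$ & $(\Z/2)^2$ & $m(0,0)=2$, $m(1,0)=m(0,1)=1/2$, $m(1,1)=1$\\
\hline
$OG10$ & $\Z/3$ & $m(0)=4$, $m(\pm1)=8/3$\\
\hline
\end{tabular}
\end{center}

\begin{ex}
On manifolds of $K3^{[4]}$ type there are seven kinds of primitive wall classes \cite{mo}, and deformation invariance needs an example of each. By Theorem \ref{thm:main}, those of squares $-13/6$, $-8/3$ and $-7/2$ already force those of squares $-1/6$, $-2/3$ and $-3/2$. Likewise, in type $OG10$, the squares $-4$ and $-8/3$ force the squares $-2$ and $-2/3$.
\end{ex}

\end{document}
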